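\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{mainth}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{fact}[lemma]{Fact}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\uK}{{}^{*}\!K}
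\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ddc}{\mathrm{dd}^c}

\begin{document}

\title[Periodic points of regular automorphisms]{Equidistribution of periodic points of regular polynomial automorphisms over non-archimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the periodic points of a regular polynomial automorphism of affine space equidistribute to the equilibrium measure on the Berkovich space, in every dimension and over every algebraically closed complete non-archimedean field of characteristic $0$. The residue characteristic is arbitrary, and no arithmetic condition is imposed on the coefficients. The corresponding theorem is due to Bedford, Lyubich and Smillie and to Dinh and Sibony over the complex numbers, and to Lee for maps defined over a number field. The proof combines pluripotential theory with the construction of a polynomial of low degree which is small at all nearly degenerate periodic points. The statement is false in every positive characteristic.
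\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix an algebraically closed field $K$ of characteristic $0$ with a non-trivial non-archimedean absolute value $|\cdot|$ for which it is complete. The Berkovich analytification $\sA^k$ of the affine space $\bA^k$ over $K$, $k\ge2$, is locally compact and contains $K^k$ as a dense subset. We write $\|\cdot\|$ for the maximum of the moduli of the entries of a vector or a matrix, and of the coefficients of a polynomial.

Let $f$ be a polynomial automorphism of $\bA^k$ with $d_\pm:=\deg f^{\pm1}>1$. We assume that $f$ is {\itshape regular} in the sense of Sibony \cite{Sibony}: the indeterminacy sets $I_+$ of $f$ and $I_-$ of $f^{-1}$ in $\bP^k$ are disjoint. H\'enon maps and their compositions are the basic examples. There is an integer $0<s<k$ such that
\begin{gather}
 \dim I_-=s-1,\quad \dim I_+=k-s-1,\quad d:=d_+^s=d_-^{k-s}\label{eq:degrees}
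\end{gather}
(see \cite{Sibony} or \cite[\S1]{DS}, and apply the Lefschetz principle). The Green functions and the equilibrium measure of $f$ on $\sA^k$ are
\begin{gather*}
 G^\pm:=\lim_{n\to\infty}\frac{\log^+\|f^{\pm n}\|}{d_\pm^n},\quad
 G_f:=\max\{G^+,G^-\},\quad \mu_f:=(\ddc G_f)^k;
\end{gather*}
see Section \ref{sec:background}. Each iterate $f^n$, $n\in\bN$, has finitely many fixed points. Counting them with multiplicity, set
\begin{gather*}
 \nu_n:=\frac{1}{d^n}\sum_{x\in K^k:f^n(x)=x}\delta_x.
\end{gather*}
Our main result is the following.

\begin{mainth}\label{th:main}
 Let $K$ be an algebraically closed, complete, non-trivially valued non-archimedean field of characteristic $0$, with any residue characteristic. For every $k\ge 2$ and every regular polynomial automorphism $f$ of $\bA^k$ over $K$,
 \begin{gather}
  \lim_{n\to\infty}\nu_n=\mu_f\quad\text{weakly on }\sA^k.\label{eq:main}
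 \end{gather}
 The same holds if the points are counted without multiplicity, or if only those of exact period $n$ are counted.
\end{mainth}

Over $\bC$, the convergence \eqref{eq:main} is due to Bedford, Lyubich and Smillie \cite{BLS} for $k=2$ and to Dinh and Sibony \cite{DS} for all $k$. For $k=2$, de Th\'elin, Dinh and Kaufmann \cite{DDK} have obtained an exponential rate. These proofs rest on the hyperbolicity of the equilibrium measure. A non-archimedean $f$ need not have any hyperbolicity, since it can be an isometry of a polydisk containing all its periodic points.

For rational functions of one variable over $K$, the equidistribution of periodic points is due to Favre and Rivera-Letelier \cite[Th\'eor\`eme B]{FR}; see also Okuyama \cite{Okuyama}. In higher dimensions, the general results known to us come from heights. For $f$ defined over a number field, Lee \cite[Theorem A]{Lee} deduced from Yuan's theorem \cite{Yuan} that the Galois orbits of a generic sequence of periodic points equidistribute at every place. Guo, Shang, Yang and Yuan \cite{GSYY} have extended the equidistribution of small points to the {\itshape fully transcendental} valuations of finitely generated fields. They also showed that it fails at other valuations, such as those given by the embeddings $\bQ(t)\to\bQ_p$. These results do not cover a quadratic H\'enon map over $\bQ_p$ with a transcendental coefficient, and to our knowledge \eqref{eq:main} was open even in that case. Theorem \ref{th:main} concerns all the points of a given period rather than a single Galois orbit, and its proof uses no heights.

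To state the main step, put
\begin{gather*}
 n_+:=\lfloor sn/k\rfloor,\quad n_-:=n-n_+,\quad D_n:=d^{n/k},\\
 F_n:=f^{n_+}-f^{-n_-},\quad J_n:=\det F_n',
\end{gather*}
where the prime on a map denotes its Jacobian matrix. The degree of the polynomial map $F_n$ is comparable to $D_n$, its zero scheme is the fixed scheme of $f^n$, and $J_n$ vanishes at its multiple zeros.

\begin{mainth}\label{th:aux}
 Let $K$ and $f$ be as in Theorem $\ref{th:main}$. For every $\epsilon>0$ there is a $C>0$ such that, for every large $n$, some $Q_n\in K[z_1,\dots,z_k]$ satisfies
 \begin{gather}
  \deg Q_n\le\epsilon D_n,\qquad \|Q_n\|\ge e^{-\epsilon D_n},\label{eq:size}\\
  |Q_n|\le e^{Cn}\max\{\|F_n\|,|J_n|\}\quad\text{on }\{\|F_n\|\le1\}\subset\sA^k.\label{eq:small}
 \end{gather}
\end{mainth}

The polynomial $J_n$ itself satisfies \eqref{eq:small}, so the content is the factor $\epsilon$ in \eqref{eq:size}.

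In Section \ref{sec:main}, we deduce Theorem \ref{th:main} from Theorem \ref{th:aux}. In dimension one, equidistribution is governed by the normalized logarithmic proximity of $f^n$ to the identity \cite[Theorem 1]{Okuyama}. Here the error is an integral of $D_n^{-1}\log^+(1/\|F_n\|)$ over a set which stays away from $K^k$. On that set, Hensel's lemma forces $J_n$ to be small wherever $F_n$ is small. Hence $F_n$ can be replaced by $Q_n$, and a Chern--Levine--Nirenberg inequality applies.

In Section \ref{sec:aux}, we prove Theorem \ref{th:aux} by counting dimensions in a space of $1$-jets. Several of the ideas have precedents. Dinh and Sibony \cite{DS} lift the graph of $f^n$ to a bundle of tangent data in order to control its tangencies with the diagonal, and Ellenberg, Solymosi and Zahl \cite{ESZ} count tangencies of curves by passing a polynomial of low degree through their lifts. Splitting off a fixed long iterate is a device of Silverman \cite{Silverman}. The group $\Gamma$ below is a variant of the Galois groups in \cite{Malgrange,vdPS}, although we use no result from those theories. We do use the complex theorem of \cite{DS}, through its algebraic consequence Fact \ref{th:DS}.

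In Section \ref{sec:example}, we specialize to the plane, and show that \eqref{eq:main} can fail in every positive characteristic. This leaves the following question.

\begin{problem}
 Classify the regular polynomial automorphisms over non-archimedean fields of positive characteristic for which \eqref{eq:main} fails.
\end{problem}

\section{Background}\label{sec:background}

We refer to \cite{Berkovich} for Berkovich spaces, and to \cite{CL,CLD,BGM} for Monge--Amp\`ere measures on them. A point $y\in\sA^k$ is treated as a vector with coordinates in its completed residue field. For $\rho>0$, let $\zeta_\rho\in\sA^k$ be the sup-norm on the polydisk $\{\|z\|\le\rho\}$, so that $\zeta_\rho\to0$ as $\rho\to0$. The letter $C$ denotes constants which may change from line to line, but never depend on $n$ or on the point considered.

Let $\cP$ be the set of locally uniform limits on $\sA^k$ of functions of the form $N^{-1}\log\max_i|P_i|$, where $N\in\bN$ and the finitely many $P_i\in K[z]$ have no common zero. This set contains the constants, and is stable under sums, maxima, positive multiples, and composition with polynomial maps.

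\begin{fact}[{\cite[\S5, \S6]{CLD}, \cite[\S2]{BGM}}]\label{th:MA}
 To $u_1,\dots,u_k\in\cP$ is associated a positive Radon measure $\ddc u_1\wedge\dots\wedge\ddc u_k$ on $\sA^k$. It is symmetric, additive and positively homogeneous in each $u_i$, and weakly continuous under locally uniform convergence. Moreover:
 \begin{enumerate}
  \item[(a)] Its restriction to an open set depends only on the restrictions of the $u_i$, and is zero if one of them is constant there.
  \item[(b)] Let $u,\tilde u,v\in\cP$, with $u-\tilde u$ compactly supported, and let $T=\ddc u_2\wedge\dots\wedge\ddc u_k$. Then
  \[\int v\,(\ddc u-\ddc\tilde u)\wedge T=\int(u-\tilde u)\,\ddc v\wedge T.\]
  \item[(c)] If $F:\bA^k\to\bA^k$ is finite, then $(\ddc\log\max\{\|F\|,\rho\})^k=F^*\delta_{\zeta_\rho}$.
 \end{enumerate}
 The pullback $F^*$ of measures counts preimages with multiplicity. It is functorial and weakly continuous (see \cite[\S6]{Gignac}).
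\end{fact}

We need a form of the Chern--Levine--Nirenberg inequality which requires no lower bound for $u_2,\dots,u_k$ on the domain of integration.

\begin{lemma}\label{th:CLN}
 For $A,R\ge1$ there is a $C_0>0$ with the following property. Let $u_1,\dots,u_k\in\cP$ be bounded above by $A(1+\log^+\|z\|)$ and non-negative on $\{\|z\|>R\}$, and let $u_1\ge0$ everywhere. Then for every non-zero $Q\in K[z]$,
 \begin{gather*}
  \int_{\|z\|\le R}\Bigl(1+\log^+\frac1{|Q|}\Bigr)\bigwedge_{i=1}^k\ddc u_i
  \le C_0\Bigl(1+\deg Q+\log^+\frac1{\|Q\|}\Bigr).
 \end{gather*}
\end{lemma}

\begin{proof}
 We claim that there are $C$ and $R''\ge R'\ge R$, depending only on $A$ and $R$, such that every $v\in\cP$ with $v\le0$ on $\{\|z\|\le R''\}$ satisfies
 \begin{gather}
  \int_{\|z\|\le R}(-v)\bigwedge_{i=1}^k\ddc u_i\le -C\,v(\zeta_{R'}).\label{eq:claim}
 \end{gather}
 Put $\lambda:=(A+1)\log^+(\|z\|/2R)$ and $\tilde u_i:=\max\{u_i,\lambda\}$. The functions $\tilde u_i-\lambda\ge0$ have compact support in an open polydisk $\sB$ about $0$, of radius $>2R$, which depends only on $A$ and $R$. By Fact \ref{th:MA}(a) and (b), for every product $T$ of $k-1$ factors,
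 \begin{gather}
  \int_{\sB}(-v)\,\ddc\tilde u_i\wedge T\le\int_{\sB}(-v)\,\ddc\lambda\wedge T.\label{eq:sweep}
 \end{gather}
 Let $v\le0$ on $\sB$. If all the $u_i$ are non-negative, then $\tilde u_i=u_i$ on $\{\|z\|<2R\}$. Applying \eqref{eq:sweep} $k$ times then gives \eqref{eq:claim}, since $(\ddc\lambda)^k=(A+1)^k\delta_{\zeta_{2R}}$.

 In general, \eqref{eq:sweep} for $i=1$ bounds the left side of \eqref{eq:claim} by the integral of $-v$ over $\sB$ against $\ddc\lambda\wedge\bigwedge_{i\ge2}\ddc u_i$. By Fact \ref{th:MA}(a), applied on $\{\|z\|<2R\}$ and on $\{\|z\|>R\}$, this measure is unchanged if each $u_i$ is replaced by $\max\{u_i,0\}$. The first case, for $A+1$ and the radius of $\sB$, now gives \eqref{eq:claim}.

 To prove the lemma we may assume $\|Q\|\le1$. Apply \eqref{eq:claim} to
 \[v=\max\{\log|Q|,-N\}-1-(\deg Q)\log R'',\]
 use $|Q(\zeta_{R'})|\ge\|Q\|$, and let $N\to\infty$.
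\end{proof}

\begin{lemma}\label{th:test}
 The functions $\log^+|P|$, $P\in K[z]$, span a dense subspace of the continuous functions on any compact subset of $\sA^k$.
\end{lemma}

\begin{proof}
 The differences of functions $N^{-1}\log^+\max_i|P_i|$ form a $\bQ$-vector lattice which separates points and contains a non-zero constant. They are dense by the Stone--Weierstrass theorem. Given $P_0,\dots,P_r$, choose $c_1,\dots,c_N$ in the unit disk of $K$ with distinct residues. At any point of $\sA^k$, the equality $|\sum_ic_j^iP_i|=\max_i|P_i|$ fails for at most $r$ indices $j$. Hence $N^{-1}\sum_j\log^+|\sum_ic_j^iP_i|$ tends to $\log^+\max_i|P_i|$ locally uniformly as $N\to\infty$.
\end{proof}

We turn to dynamics. Kawaguchi \cite[Theorem A]{Kawaguchi} proved that the limits $G^\pm$ exist on $K^k$ and that $G_f-\log^+\|z\|$ is bounded there. Since $G^+\circ f=d_+G^+$ and $G^-\circ f^{-1}=d_-G^-$, it follows that
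\begin{gather}
 \log^+\|f^i\|=\max\{d_+^iG^+,d_-^{-i}G^-\}+O(1)\label{eq:green}
\end{gather}
uniformly in $i\in\bZ$. So the limits are uniform on bounded sets. By the density of $K^k$, they exist on $\sA^k$, belong to $\cP$, and satisfy \eqref{eq:green} there. In particular,
\begin{gather}
 \|f^i(x)\|\le C\max\{1,\|x\|,\|f^n(x)\|\}\quad\text{for }0\le i\le n.\label{eq:convex}
\end{gather}

\begin{lemma}\label{th:Fn}
 There are $R_0,L\ge1$ such that the following hold for all $n\in\bN$.
 \begin{enumerate}
  \item[(i)] The map $F_n$ is finite, and uniformly in $n$,
  \[\log^+\|F_n\|=\max\{d_+^{n_+}G^+,d_-^{n_-}G^-\}+O(1).\]
  \item[(ii)] Let $\|F_n(y)\|\le1$ and $-n_-\le i,j\le n_+$. Then $\|f^i(y)\|\le R_0$. If $x$, with coordinates in any valued extension, satisfies $\|x-f^i(y)\|\le L^{-n}$, then $\|f^{j-i}(x)-f^j(y)\|\le L^n\|x-f^i(y)\|$.
 \end{enumerate}
 Moreover, $\mu_f$ is a probability measure supported in $\{\|z\|\le R_0\}$, and
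 \begin{gather}
  \lim_{n\to\infty}d^{-n}F_n^*\delta_{\zeta_1}=\mu_f\quad\text{weakly}.\label{eq:gauss}
 \end{gather}
\end{lemma}

\begin{proof}
 Let $f_\pm$ be the homogeneous part of degree $d_\pm$ of $f^{\pm1}$. Its zero set $\hat I_\pm\subset K^k$ is the cone over $I_\pm$. We claim that if $\Lambda$ is a linear map on $K^k\times K^k$ whose kernel meets $\hat I_+\times\hat I_-$ only at $0$, then
 \begin{gather}
  \log^+\|\Lambda(f^{-j},f^i)\|=\max\{d_+^iG^+,d_-^jG^-\}+O(1)\label{eq:linear}
 \end{gather}
 uniformly for $i,j\ge0$ with $i+j\ge1$. Put $x=f^{-j}(y)$, $w=f^i(y)$, and suppose that $R:=\max\{\|x\|,\|w\|\}\ge1$. By \eqref{eq:convex}, $\|f(x)\|$ and $\|f^{-1}(w)\|$ are at most $CR$. Hence $\|f_+(x)\|\le CR^{d_+-1}$ and $\|f_-(w)\|\le CR^{d_--1}$. The homogeneous Nullstellensatz gives
 \[1\le C\max\{\|f_+(x)\|R^{-d_+},\|f_-(w)\|R^{-d_-},\|\Lambda(x,w)\|R^{-1}\},\]
 so $R\le C\max\{1,\|\Lambda(x,w)\|\}$. With \eqref{eq:green}, this proves \eqref{eq:linear}.

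 The choice $\Lambda(x,w)=w-x$ gives the estimate in (i). Thus $F_n$ is proper, hence finite. The first assertion of (ii) follows from (i) and \eqref{eq:green}. The second follows by induction, with $L$ a Lipschitz constant of $f^{\pm1}$ on $\{\|z\|\le R_0\}$.

 By \eqref{eq:degrees}, there are linear maps $\pi_+:K^k\to K^s$ and $\pi_-:K^k\to K^{k-s}$ with $\ker\pi_\pm\cap\hat I_\mp=\{0\}$. By \eqref{eq:linear} for $\Lambda=(\pi_+w,\pi_-x)$, the map $\Pi_t:=(\pi_+f^{st},\pi_-f^{-(k-s)t})$ is finite for each $t\in\bN$. By \eqref{eq:linear} for $\Lambda=(x,\pi_+w)$ with $j=0$, and symmetrically, $d_\pm^{-i}\log^+\|\pi_\pm f^{\pm i}\|\to G^\pm$ locally uniformly.

 For $\alpha,\beta\in\bN$, let $\Xi$ raise the first $s$ coordinates to the power $\alpha$ and the others to the power $\beta$. Then $\Xi^*\delta_{\zeta_1}=\alpha^s\beta^{k-s}\delta_{\zeta_1}$. Applying Fact \ref{th:MA}(c) to $\Xi\circ\Pi_t$ and to $\Pi_t$, dividing by $d^{kt}$ and letting $t\to\infty$, we get
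 \[(\ddc\max\{\alpha G^+,\beta G^-\})^k=\alpha^s\beta^{k-s}\mu_f.\]
 So $D_n^{-1}\max\{d_+^{n_+}G^+,d_-^{n_-}G^-\}$ has Monge--Amp\`ere measure $\mu_f$. This function depends only on $n$ modulo $k$, so \eqref{eq:gauss} follows from (i). The measures $F_n^*\delta_{\zeta_1}$ are supported in $\{\|z\|\le R_0\}$. Finally, by (i), $F_{kt}$ extends to an endomorphism of $\bP^k$ of algebraic degree $d^t$. Hence $F_{kt}^*\delta_{\zeta_1}$ has mass $d^{kt}$, and $\mu_f$ has mass $1$.
\end{proof}

In particular, $\nu_n=d^{-n}F_n^*\delta_0$ is supported in $\{\|z\|\le R_0\}$, and its mass tends to $1$. A fixed point $x$ of $f^n$ is called {\itshape simple} if $\det(1-(f^n)'(x))\ne0$.

\begin{fact}\label{th:DS}
 For every proper algebraic subset $Z\subset\bA^k$, the number of simple fixed points of $f^n$ in $K^k\setminus Z$ is $(1+o(1))d^n$ as $n\to\infty$.

 Indeed, $f$ and $Z$ are defined over the algebraic closure of a finitely generated field. This closure contains the coordinates of all periodic points, and embeds in $\bC$. By \cite[Theorem 1.2]{DS}, the saddle points of period $n$, each with weight $d^{-n}$, equidistribute to the complex equilibrium measure. This probability measure is a product of currents with continuous local potentials on $\bC^k$, so it gives no mass to $Z$.
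\end{fact}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

In this section we take Theorem \ref{th:aux} for granted. Fix $P\in K[z]$, and put
\begin{gather*}
 \psi:=\log^+|P|,\qquad W:=\{y\in\sA^k:|P(y)-c|\ge1\text{ for all }c\in K\},\\
 u_{n,\rho}:=D_n^{-1}\log\max\{\|F_n\|,\rho\},\qquad
 \tau_{n,\rho}:=\ddc\psi\wedge(\ddc u_{n,\rho})^{k-1}
\end{gather*}
for $0<\rho\le1$. The function $\psi$ is constant on each open set $\{|P-c|<1\}$, so $\tau_{n,\rho}$ is supported in $W$.

\begin{lemma}\label{th:error}
 For all $n\in\bN$ and $0<\rho<1$,
 \begin{gather*}
  0\le\frac1{d^n}\int\psi\,\rd(F_n^*\delta_{\zeta_1}-F_n^*\delta_{\zeta_\rho})
  \le\frac1{D_n}\int_{W\cap\{\|F_n\|<1\}}\log\frac1{\|F_n\|}\,\rd\tau_{n,\rho}.
 \end{gather*}
\end{lemma}

\begin{proof}
 By Fact \ref{th:MA}(b) and (c), the middle term equals
 \[\sum_{i=0}^{k-1}\int(u_{n,1}-u_{n,\rho})\,\ddc\psi\wedge(\ddc u_{n,1})^i\wedge(\ddc u_{n,\rho})^{k-1-i}.\]
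 We have $0\le u_{n,1}-u_{n,\rho}\le D_n^{-1}\log^+(1/\|F_n\|)$. So the integrand vanishes outside the open set $\{\|F_n\|<1\}$. Since $u_{n,1}=0$ on that set, only the term $i=0$ remains.
\end{proof}

\begin{lemma}\label{th:hensel}
 There is a $C>0$ such that $|J_n|^2\le e^{Cn}\|F_n\|$ on $W\cap\{\|F_n\|\le1\}$ for all $n\in\bN$.
\end{lemma}

\begin{proof}
 Fix $c\in K$ with $|c|\ge R_0$. Fix $\varpi\in K^*$ with $|\varpi|\le L^{-1}$, so small that $|P(x)-P(y)|<1$ whenever $\|y\|\le R_0$ and $\|x-y\|\le|\varpi|$.

 Let $y\in W$ with $\|F_n(y)\|\le1$. By Lemma \ref{th:Fn}(ii), the polynomial map $\phi(\xi):=c^{-1}F_n(y+\varpi^n\xi)$ is bounded by $1$ on the unit polydisk over every valued extension, so its coefficients are integral. If $\|\phi(0)\|<|\det\phi'(0)|^2$, Hensel's lemma in several variables gives a zero $x$ of $F_n$ with $\|x-y\|\le|\varpi|$. Since $F_n^{-1}(0)$ is finite over the algebraically closed field $K$, we have $x\in K^k$. Then $P(x)\in K$ and $|P(y)-P(x)|<1$, contrary to $y\in W$. Therefore $|c|^{-1}\|F_n(y)\|\ge|\varpi^n/c|^{2k}|J_n(y)|^2$.
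\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:main}$]
 Fix $\epsilon>0$, and take $Q_n$ as in Theorem \ref{th:aux}. By \eqref{eq:small} and Lemma \ref{th:hensel}, for large $n$,
 \[\log\frac1{\|F_n\|}\le2\log^+\frac1{|Q_n|}+Cn\quad\text{on }W\cap\{\|F_n\|<1\}.\]
 By Lemma \ref{th:Fn}, the functions $\psi,u_{n,\rho},\dots,u_{n,\rho}$ satisfy the hypotheses of Lemma \ref{th:CLN}, with $R=R_0$ and with $A$ independent of $n$, $\rho$ and $\epsilon$. Apply that lemma to $Q=Q_n$ and to $Q=1$. By \eqref{eq:size}, the right side in Lemma \ref{th:error} is at most $4C_0\epsilon+Cn/D_n$ uniformly in $\rho$, where $C_0$ depends only on $f$ and $P$. Letting $\rho\to0$, we get
 \[0\le\int\psi\,\rd(d^{-n}F_n^*\delta_{\zeta_1}-\nu_n)\le4C_0\epsilon+\frac{Cn}{D_n}.\]
 Let $n\to\infty$ and then $\epsilon\to0$. By \eqref{eq:gauss}, $\int\psi\,\rd\nu_n\to\int\psi\,\rd\mu_f$. All these measures have bounded mass and are supported in $\{\|z\|\le R_0\}$, so Lemma \ref{th:test} gives \eqref{eq:main}.

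 By Fact \ref{th:DS}, the multiple fixed points carry mass $o(1)$ for $\nu_n$. The number of points whose exact period is a proper divisor of $n$ is $O(d^{n/2})$. This gives the remaining assertions.
\end{proof}

\section{Proof of Theorem \ref{th:aux}}\label{sec:aux}

We cut an almost periodic orbit of length $n$ into a short piece, of fixed length $\ell$, and a long piece. If the orbit is degenerate, then the $1$-jet of $f^{n-\ell}$ along the long piece lies on a variety whose degree is controlled by the short piece. We find an equation of low degree for that variety, and evaluate it on the jet of $f^{n-\ell}$. To know that the result is not too small, we must first find all the approximate algebraic relations satisfied by these jets.

The following observation will be used twice.

\begin{lemma}\label{th:plucker}
 Let $R$ be a polynomial ring over a field $\kappa$, and let $\sigma$ be a bijection of $R^N$ which is semilinear over a $\kappa$-automorphism of $R$. If $\cN\subset\operatorname{Frac}(R)^N$ is a $\sigma$-invariant subspace of dimension $r$, then $\bigwedge^r\cN$ is spanned by some $\omega\in\bigwedge^rR^N$ with $\sigma\omega=c\omega$, $c\in\kappa^*$.
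\end{lemma}

\begin{proof}
 Choose a generator $\omega$ whose coordinates lie in $R$ and have no common factor. Then $\sigma\omega$ is another such generator, so the two differ by a unit of $R$.
\end{proof}

\begin{definition}
 Let $A$ be a variable $k\times k$ matrix, and put $\hat f(z,A):=(f(z),f'(z)A)$. We denote by $\cS$ the algebra of all $\varphi\in K[z,A]$ such that the degrees of $\varphi\circ\hat f^j$, $j\ge0$, are bounded.
\end{definition}

Since $\det f'$ is a non-zero constant, $\hat f$ is a polynomial automorphism and $\det A\in\cS$.

\begin{lemma}\label{th:noinvariant}
 We have $\cS\cap K[z]=K$. The union of the graphs of $f^j$, $j\in\bZ$, is Zariski dense in $\bA^k\times\bA^k$.
\end{lemma}

\begin{proof}
 If $\cS\cap K[z]\ne K$, then some finite-dimensional subspace of $K[z]$ strictly containing $K$ is invariant under composition with $f$. It contains a non-constant $P$ with $P\circ f=cP+c'$, where $c,c'\in K$. If $c=1$, then $c'=0$, because $f$ has a periodic point. If $c\ne1$, we arrange $c'=0$ by adding a constant to $P$. By Fact \ref{th:DS}, some $f^n$ has a simple fixed point $x$ with $P(x)\ne0$ and $P'(x)\ne0$. Then $c^n=1$ and $P'(x)(f^n)'(x)=P'(x)$, which is a contradiction.

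 Fix $m$, and let $\cN$ be the $K(z)$-span of the polynomials $q(z,w)$ of degree $\le m$ in $w$ which vanish on all the graphs. It is invariant under $q\mapsto q(f(z),w)$. By Lemma \ref{th:plucker} and the first assertion, $\cN$ has constant Pl\"ucker coordinates, so it has a basis in $K[w]$. All elements of $\cN$ vanish for $w=z$, so $\cN=0$.
\end{proof}

The field $\operatorname{Frac}\cS\subset K(z,A)$ is finitely generated over $K$. The right translations $A\mapsto AB$ commute with $\hat f$ and do not increase degrees. So we can fix a finite-dimensional subspace $S\subset\cS$ which contains $\det A$, generates the field $\operatorname{Frac}\cS$, and is stable under $\hat f$ and under all right translations.

Let $V$ be the dual of $S$. Matrices act on $V$ on the right, polynomially in their entries, and $\hat f$ induces an element $g\in\GL(V)$ commuting with this action. Let $\Theta(z)\in V$ be evaluation at $(z,1)$. Then $\Theta(z)\cdot A$ is evaluation at $(z,A)$, and
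\begin{gather}
 \Theta(f^j(z))\cdot(f^j)'(z)=g^j\Theta(z)\quad\text{for all }j\in\bZ.\label{eq:theta}
\end{gather}

\begin{lemma}\label{th:structure}
 There is a $\theta\in V$, with stabilizer $\Gamma\subset\GL_k$, such that:
 \begin{enumerate}
  \item[(i)] $U:=\Theta^{-1}(\theta\cdot\GL_k)$ is a dense Zariski open set, and $f(U)=U$;
  \item[(ii)] the principal $\Gamma$-bundle $E:=\{(z,A)\in U\times\GL_k:\Theta(z)\cdot A=\theta\}$ over $U$ is irreducible;
  \item[(iii)] $\Gamma$ is connected, and its ideal in $K[B]$ is generated by the components of $\theta\cdot B-\theta$;
  \item[(iv)] $g\theta=\theta\cdot\gamma$ for some $\gamma\in\GL_k(K)$ which normalizes $\Gamma$, a Borel subgroup $\Gamma_1$ of $\Gamma$, and a maximal torus $T$ of $\Gamma_1$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 Let $Y\subset V$ be the closure of the image of the map $\pi(z,A):=\Theta(z)\cdot A$ on $\bA^k\times\GL_k$. Its function field is $\operatorname{Frac}\cS$. A non-zero $\GL_k$-invariant element $\varphi_1/\varphi_2$ of this field, with $\varphi_i\in\cS$, equals $P_1/P_2$ for some coprime $P_i\in K[z]$. Then $P_i$ divides $\varphi_i$, so $P_i\in\cS\cap K[z]=K$. By Rosenlicht's theorem, $Y$ has a dense open orbit $\theta\cdot\GL_k$. By \eqref{eq:theta}, $g$ preserves $Y$, hence this orbit, and (i) follows.

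 The field $\operatorname{Frac}\cS$ is algebraically closed in $K(z,A)$. Indeed, any algebraic element, multiplied by a suitable non-zero element of $\cS$, becomes a root $\varphi$ of a monic polynomial with coefficients $\varphi_i\in\cS$. Then $\varphi\in K[z,A]$ and $\deg(\varphi\circ\hat f^j)\le\max_i\deg(\varphi_i\circ\hat f^j)$, so $\varphi\in\cS$. Hence the general fiber of $\pi$ is irreducible. The fibers over the open orbit are translates of one another, which gives (ii).

 If $\bA^k\setminus U$ had components of codimension one, the reduced equation $P$ of their union would satisfy $P\circ f=cP$, contrary to Lemma \ref{th:noinvariant}. As $K$ has characteristic $0$, it follows by purity that $U$ is simply connected. Now $E/\Gamma^\circ\to U$ is a connected finite \'etale cover of degree $[\Gamma:\Gamma^\circ]$, where $\Gamma^\circ$ is the identity component. So $\Gamma$ is connected. Since $\det A\in S$, the equations $\theta\cdot B=\theta$ include $\det B=1$. They therefore define a group scheme, which is reduced in characteristic $0$. This proves (iii).

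 Write $g\theta=\theta\cdot\gamma$. Since $g\theta$ also has stabilizer $\Gamma$, the matrix $\gamma$ normalizes $\Gamma$. All pairs $(\Gamma_1,T)$ are conjugate in $\Gamma$, so (iv) holds after multiplying $\gamma$ by an element of $\Gamma$.
\end{proof}

Fix a non-principal ultrafilter $\cU$ on $\bN$; ``almost all $n$'' will refer to $\cU$. Let $\uK:=K^{\bN}/\cU$, and let
\[\cR:=\{(c_n)\in\uK:\text{for some }C,\ |c_n|\le e^{Cn}\text{ for almost all }n\}.\]
This is a valuation ring of $\uK$ containing $K$. Its maximal ideal $\fm$ consists of the {\itshape negligible} sequences, that is, those with $|c_n|\le e^{-Cn}$ for almost all $n$, for every $C$. We use the same word for sequences of real numbers. Put $\kappa:=\cR/\fm$.

A polynomial $q$ over $\cR$ is represented by a sequence $(q_n)$ of polynomials over $K$ of bounded degree with $\|q_n\|\le e^{Cn}$. The sequences $(g^n)$ and $(\gamma^n)$ are invertible matrices over $\cR$, and we write them simply as $g^n$ and $\gamma^n$. Put
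\[\Delta_n(B):=\det(1-B\gamma^n),\qquad\Delta:=(\Delta_n)\in\cR[\Gamma]:=\cR\otimes_KK[\Gamma].\]

\begin{lemma}\label{th:Delta}
 The image of $\Delta$ in $\kappa[\Gamma]$ is not zero. Consequently, $\cR[\Gamma]/(\Delta)$ is a torsion-free $\cR$-module.
\end{lemma}

\begin{proof}
 For every large $n$, Fact \ref{th:DS} gives a simple fixed point $x\in U$ of $f^n$. Take $A$ with $\Theta(x)\cdot A=\theta$. By \eqref{eq:theta} and $g^n\theta=\theta\cdot\gamma^n$, we have $A^{-1}(f^n)'(x)A\in\Gamma\gamma^n$. So $\Delta_n\not\equiv0$ on $\Gamma$.

 Every automorphism of a connected linear algebraic group preserves a Borel subgroup \cite[Theorem 7.2]{Steinberg}. Hence every element of $\Gamma\gamma^n$ is conjugate under $\Gamma$ to an element of $\Gamma_1\gamma^n$. The unipotent radical of $\Gamma_1$ is normal in the group generated by $\Gamma_1$ and $\gamma$, so it acts trivially on the composition factors of $K^k$ under that group. It follows that $\Delta_n\not\equiv0$ on $T$.

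 The matrix $\gamma^n$ permutes the weight spaces of $T$ in $K^k$. Computing the determinant cycle by cycle, we see that $\Delta_n|T$ is a product of at most $k$ factors $1-b^{nr}\chi$. Here $r\le k$ is the length of a cycle, the character $\chi$ is the product of its weights, and $b$ is an eigenvalue of $\gamma$. If $\chi$ is non-trivial, the factor has norm $\ge1$ as a Laurent polynomial on $T$. If $\chi$ is trivial, the factor is a non-zero constant $1-b^{nr}$.

 For fixed $b\in K^*$, every non-zero number $1-b^N$, $N\in\bN$, has modulus at least $e^{-CN}$. To see this, choose $\rho<1$ such that the logarithm is an isometry on $\{|x-1|\le\rho\}$. The integers $N$ with $|b^N-1|\le\rho$ form a group $N_0\bZ$. For positive $N$ in this group, $|b^N-1|=|N/N_0|\,|\log b^{N_0}|$, and $|N|\ge N^{-C}$ in characteristic $0$.

 The norm of Laurent polynomials is multiplicative, so $\|\Delta_n|T\|\ge e^{-Cn}$ for large $n$. This proves the first assertion. Since $\kappa[\Gamma]$ is a domain, multiplication by $\Delta$ preserves the ideal of $\cR$ generated by the coefficients of an element of $\cR[\Gamma]$ in a basis of $K[\Gamma]$. So $c\varphi=\Delta\varphi_1$ with $0\ne c\in\cR$ implies $c\mid\varphi_1$, which is the second assertion.
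\end{proof}

Let $M$ be a variable $k\times k$ matrix, and let $H(m)$ be the dimension of the space of restrictions to $\Gamma$ of polynomials of degree $\le m$. For large $m$, $H$ agrees with a non-zero polynomial, so
\begin{gather}
 H(m)-H(m-k)=o(H(m)).\label{eq:hilbert}
\end{gather}
For a fixed $\ell\in\bN$, put
\begin{gather*}
 \iota_n(x):=(x,f^{n-\ell}(x),(f^{n-\ell})'(x)),\\
 \Omega_n(R):=\{x\in\sA^k:\|x\|\le R,\ \|f^{n-\ell}(x)\|\le R\}.
\end{gather*}
Let $\fa$ be the set of $\Phi\in\cR[z,w,M]$ such that $\sup_{\Omega_n(R)}|\Phi_n\circ\iota_n|$ is negligible for every $R\ge1$. By \eqref{eq:convex} and the chain rule, $\|\iota_n\|\le e^{Cn}$ on $\Omega_n(R)$, with $C$ depending on $R$. So $\fa$ is an ideal containing $\fm$.

\begin{lemma}\label{th:zero}
 For every $m$, there are monomials $e_1,\dots,e_{H(m)}$ in $M$ of degree $\le m$ such that $\sum_iq_ie_i\notin\fa$ whenever the $q_i\in\cR[z,w]$ are not all zero modulo $\fm$.
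\end{lemma}

\begin{proof}
 Let $\bar\fa$ be the image of $\fa$ in $\kappa[z,w,M]$. We first show that
 \begin{gather}
  \bar\fa\cap\kappa[z,w]=0.\label{eq:dominant}
 \end{gather}
 Suppose that $q\in\fa\cap\cR[z,w]$ is non-zero modulo $\fm$. The density in Lemma \ref{th:noinvariant} persists over $\kappa$. So there is a $j\in\bZ$ such that $p_n(z):=q_n(z,f^j(z))$ satisfies $\|p_n\|\ge e^{-Cn}$ for almost all $n$.

 Put $N:=n-\ell-j$ and $\rho:=e^{-n^2}$, with $n$ large. If $\|F_N(y)\|\le\rho$, then $\|y\|\le R_0$ and $\|f^N(y)-y\|\le L^N\rho$ by Lemma \ref{th:Fn}(ii). Hence $\|f^{n-\ell}(y)-f^j(y)\|\le CL^N\rho$, and $y\in\Omega_n(R)$ for a fixed $R$. Thus the supremum of $|p_n|$ on $\{\|F_N\|\le\rho\}$ is negligible.

 That set carries the measure $d^{-N}F_N^*\delta_{\zeta_\rho}=(\ddc u)^k$, whose mass tends to $1$, where $u:=1+D_N^{-1}\log\max\{\|F_N\|,\rho\}\ge0$. But Lemma \ref{th:CLN} gives $\int\log^+(1/|p_n|)\,(\ddc u)^k\le Cn$. This contradiction proves \eqref{eq:dominant}.

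 Let $\bL$ be an algebraic closure of $\kappa(z,w)$, and let $Z$ be the set of matrices over $\bL$ at which $\bar\fa$ vanishes. By \eqref{eq:dominant}, $Z\ne\emptyset$. By \eqref{eq:theta},
 \[Z\subset\cT:=\{M:\Theta(w)\cdot M=\bar h\,\Theta(z)\},\]
 where $\bar h$ is $g^{n-\ell}$ modulo $\fm$. The matrices in $\cT$ are invertible, because $\det A\in S$. So $\cT$ is a single orbit under left multiplication by the stabilizer $\Gamma_w$ of $\Theta(w)$. This stabilizer is conjugate to $\Gamma(\bL)$, since the generic point $w$ lies in $U$. We claim that $Z$ is $\Gamma_w$-invariant, so that $Z=\cT$.

 Let $B\in\Gamma_w$. The identity $\varphi(w,BA)=\varphi(w,A)$ in $\bL[A]$ holds for $\varphi\in S$. Since $S$ generates $\operatorname{Frac}\cS$ and $w$ is generic, it holds for all $\varphi\in\cS$.

 The automorphism $\sigma(z,w,M):=(f(z),f(w),f'(w)Mf'(z)^{-1})$ satisfies $\sigma\circ\iota_n=\iota_n\circ f$, and $f^{\pm1}$ maps $\Omega_n(R)$ into $\Omega_n(R')$ with $R'$ independent of $n$. So $\bar\fa$ is $\sigma$-invariant. For any $m_1$, let $\cN$ be the $\kappa(z,w)$-span of the elements of $\bar\fa$ of degree $\le m_1$ in $M$, and let $\omega(z,w)$ be given by Lemma \ref{th:plucker}. It takes values in an exterior power of the space of polynomials in $M$ of degree $\le m_1$. Let $[A,A_1]$ be the operator on that exterior power induced by $q(M)\mapsto q(AMA_1^{-1})$, and put
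 \[\Psi(z,A_1;w,A):=[A,A_1]\,\omega(z,w).\]
 The relation $\sigma\omega=c\omega$ reads $[f'(w),f'(z)]\,\omega(f(z),f(w))=c\,\omega(z,w)$. Hence $\Psi\circ(\hat f\times\hat f)=c\Psi$, so the degree of $\Psi\circ(\mathrm{id}\times\hat f^j)$ in $(w,A)$ does not depend on $j$. Expanding the coordinates of $\Psi$ in a $K$-basis of $\kappa[z,A_1,1/\det A_1]$, we find that all the coefficients $\varphi(w,A)$ lie in $\cS$. Therefore $[B,1]\,\omega=\omega$, so $\cN\otimes\bL$ is invariant under $q(M)\mapsto q(BM)$. As $m_1$ is arbitrary, the claim follows.

 The set $\cT$ is the image of $\Gamma(\bL)$ under an invertible linear map. So there are $H(m)$ monomials of degree $\le m$ whose restrictions to $\cT$ are linearly independent over $\bL$. Since $\bar\fa$ vanishes on $\cT$, they have the required property.
\end{proof}

We now construct the auxiliary polynomial. For $t\in\bN$, take $\ell:=kt$, and parametrize the short piece of orbit by a point $v$ in its interior:
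\[z(v):=f^{st}(v),\quad w(v):=f^{-(k-s)t}(v),\quad M_0(v):=(f^\ell)'(w(v)).\]
Thus $f^\ell(w(v))=z(v)$. By \eqref{eq:degrees}, $z(v)$ and $w(v)$ have degree at most $d^t$, and $M_0=z'\cdot(w')^{-1}$ has degree at most $kd^t$. Let $\fb\subset\cR[v,M]$ be the ideal generated by the components of
\begin{gather}
 \Theta(w(v))\cdot M-g^{n-\ell}\Theta(z(v))\quad\text{and}\quad\det(1-M_0(v)M).\label{eq:generators}
\end{gather}
If $A$ is invertible and $\Theta(z(v))\cdot A=\theta$, then by \eqref{eq:theta} the linear change of variable
\begin{gather}
 M_0(v)M=AB\gamma^nA^{-1}\label{eq:change}
\end{gather}
turns the two expressions in \eqref{eq:generators} into
\begin{gather}
 g^{-\ell}(\theta\cdot B-\theta)\cdot\gamma^nA^{-1}\quad\text{and}\quad\Delta(B).\label{eq:model}
\end{gather}
Let $b_1,\dots,b_\nu$ be non-zero generators of the ideal of $\bA^k\setminus U$ in $K[z]$.

\begin{lemma}\label{th:count}
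 For every $\eta>0$, there are $t,a,m,r\in\bN$ with $a+km\le2\eta d^t$, and $\Phi\in\cR[z,w,M]\setminus\fa$ of degree $\le a$ in $(z,w)$ and $\le m$ in $M$, such that
 \begin{gather}
  b_i(v)^r\,\Phi(z(v),w(v),M)\in\fb\quad\text{for }i=1,\dots,\nu.\label{eq:member}
 \end{gather}
\end{lemma}

\begin{proof}
 By \eqref{eq:hilbert}, we can fix $m\ge k$ with
 \begin{gather}
  h:=H(m)-H(m-k)<\frac{(\eta/4)^k}{(2k)!}H(m).\label{eq:choice}
 \end{gather}
 Fix $m_1$ such that each polynomial of degree $\le m$ vanishing on $\Gamma$ is a combination of the components of $\theta\cdot B-\theta$ with coefficients of degree $\le m_1$. Neither choice involves $t$.

 Let $\cN\subset\uK(v)[M]$ be the $\uK(v)$-span of two families: the components of the first expression in \eqref{eq:generators} times the monomials in $M$ of degree $\le m_1$, and the second expression times the monomials of degree $\le m-k$. Over an algebraic closure of $\uK(v)$ we can make the substitution \eqref{eq:change}. Multiplication by $\Delta$ is injective on the coordinate ring of $\Gamma$, since $\Gamma$ is irreducible and $\Delta\ne0$. So \eqref{eq:model} shows that the polynomials of degree $\le m$ span a space of dimension at most $h$ modulo $\cN$.

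 The number of generators of $\cN$ and their degrees in $M$ are bounded independently of $t$, and their degrees in $v$ are $O(d^t)$. By Cramer's rule, the intersection of $\cN$ with the polynomials of degree $\le m$ is cut out by at most $h$ linear forms whose coefficients lie in $\uK[v]$ and have degree $\le C_md^t$, with $C_m$ independent of $t$.

 Put $a:=\lfloor\eta d^t\rfloor$, with $t$ so large that $a\ge\max\{km,C_m+1,\eta d^t/2\}$. Take the $e_i$ from Lemma \ref{th:zero}, and look for $\Phi=\sum_iq_ie_i$ with $q_i\in\uK[z,w]$ of degree $\le a$. There are at least $H(m)a^{2k}/(2k)!$ unknown coefficients. The requirement
 \[\tilde\Phi:=\Phi(z(v),w(v),M)\in\cN\]
 says that at most $h$ polynomials in $v$ of degree $\le(a+C_m)d^t$ vanish. The number of linear conditions over $\uK$ is therefore at most
 \[h\,((a+C_m)d^t+1)^k\le h\,(2ad^t)^k\le h\,(4/\eta)^ka^{2k}.\]
 By \eqref{eq:choice}, there is a non-zero solution. Since $\cR$ is a valuation ring, we can scale it to have coefficients in $\cR$, not all in $\fm$. Then $\Phi\notin\fa$ by Lemma \ref{th:zero}. By construction, $q\tilde\Phi\in\fb\cdot\uK[v,M]$ for some non-zero $q\in\uK[v]$.

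 It remains to show that $\tilde\Phi$ vanishes in the ring $\cR[v,M,1/b_i]/\fb$ for each $i$. The affine variety
 \[E_i:=\{(v,A)\in\bA^k\times\GL_k:b_i(v)\ne0,\ \Theta(z(v))\cdot A=\theta\}\]
 is integral and faithfully flat over $\{b_i\ne0\}$ by Lemma \ref{th:structure}. So the ring embeds in its base change to $E_i$. By \eqref{eq:model}, this base change is $K[E_i]\otimes_K(\cR[\Gamma]/(\Delta))$. By Lemma \ref{th:Delta}, it embeds in turn in $K[E_i]\otimes_K(\uK[\Gamma]/(\Delta))$, which is a free module over the domain $K[E_i]\otimes_K\uK$. Multiplication by $q$ is injective on this module and kills $\tilde\Phi$. So $\tilde\Phi$ vanishes there, as required.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:aux}$]
 It suffices to find, for each $\cU$, a constant $C$ which works for almost all $n$. Indeed, if the theorem failed for some $\epsilon$, there would be $n_1<n_2<\cdots$ such that $C=j$ does not work for $n_j$, and we could take $\cU$ containing $\{n_j:j\in\bN\}$.

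 Take $\eta>0$ and the data of Lemma \ref{th:count}. For large $n$ and $y\in\sA^k$, put
 \[x:=f^{-n_-+(k-s)t}(y),\quad P_n(y):=\Phi_n(\iota_n(x)),\quad Q_n:=b_1^rP_n.\]
 Then $f^{n-\ell}(x)=f^{n_+-st}(y)$.

 We first prove \eqref{eq:size}. As polynomials in $y$, both $x$ and $f^{n-\ell}(x)$ have degree at most $d_-D_nd^{-t}$. By the chain rule and the constancy of $\det f'$, the matrix $(f^{n-\ell})'(x)$ has degree at most $kd_-D_nd^{-t}$ in $y$. Hence
 \[\deg P_n\le(a+km)d_-D_nd^{-t}\le2\eta d_-D_n.\]
 Since $\Phi\notin\fa$, there are $R$ and $C$ such that, for almost all $n$, some $x\in\Omega_n(R)$ satisfies $|\Phi_n(\iota_n(x))|\ge e^{-Cn}$. At the corresponding point $y$, both
 \[G^+(y)=d_+^{-n_++st}G^+(f^{n-\ell}(x))\quad\text{and}\quad G^-(y)=d_-^{-n_-+(k-s)t}G^-(x)\]
 are at most $1$ for large $n$. So $\|y\|\le R_1$, where $R_1\ge1$ depends only on $f$. Therefore $\|P_n\|\ge e^{-Cn}R_1^{-\deg P_n}$. The factor $b_1^r$ does not depend on $n$, and $n=o(D_n)$. So \eqref{eq:size} holds for almost all $n$, provided that $\eta$ was chosen with $2\eta d_-(1+\log R_1)<\epsilon$.

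 We next prove \eqref{eq:small}. Let $\|F_n(y)\|\le1$, and put
 \[y_\pm:=f^{\pm n_\pm}(y),\quad\phi:=f^{(k-s)t},\quad v:=\phi(f^{n-\ell}(x)),\quad M:=(f^{n-\ell})'(x).\]
 Then $x=\phi(y_-)$, $w(v)=f^{n-\ell}(x)$, $z(v)=f^n(x)=\phi(y_+)$, and $y_+-y_-=F_n(y)$. By Lemma \ref{th:Fn}(ii), the points $f^i(y)$ with $-n_-\le i\le n_++\ell$ are bounded independently of $n$ and $y$. Consequently
 \[\|M\|\le e^{Cn},\quad\|(f^n)'(y_-)\|\le e^{Cn},\quad\|z(v)-x\|\le C\|F_n(y)\|.\]

 We evaluate the expressions \eqref{eq:generators} at $(v,M)$. By \eqref{eq:theta}, the first equals $g^{n-\ell}(\Theta(x)-\Theta(z(v)))$, whose norm is at most $e^{Cn}\|F_n(y)\|$. For the second, note that
 \[M_0(v)M=(f^n)'(x)=\phi'(y_+)\,(f^n)'(y_-)\,\phi'(y_-)^{-1}.\]
 Replacing $\phi'(y_+)$ by $\phi'(y_-)$, we see that $\det(1-M_0(v)M)$ differs by at most $e^{Cn}\|F_n(y)\|$ from
 \[\det(1-(f^n)'(y_-))=(-1)^k(\det f')^{n_-}J_n(y).\]

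 The relations \eqref{eq:member} specialize, for almost all $n$, to polynomial identities whose cofactors have bounded degree and norm at most $e^{Cn}$. Also $|P_n(y)-\Phi_n(z(v),w(v),M)|\le e^{Cn}\|F_n(y)\|$. With $\beta:=\max_i|b_i|$, we conclude that
 \[\beta(v)^r|P_n(y)|\le e^{Cn}\max\{\|F_n(y)\|,|J_n(y)|\}.\]
 Finally, the ideal $(b_1,\dots,b_\nu)$ is $f$-invariant, so $\beta\le C\,\beta\circ f$ on bounded sets. The point $v$ is reached from $y$ in at most $n+\ell$ steps of the bounded orbit above. Hence $|b_1(y)|\le\beta(y)\le e^{Cn}\beta(v)$, and \eqref{eq:small} follows.
\end{proof}

\section{The case of the plane}\label{sec:example}

By Friedland and Milnor \cite{FM}, a polynomial automorphism $f$ of $\bA^2$ with $\lim_n(\deg f^n)^{1/n}>1$ is conjugate to a composition of H\'enon maps, which is regular. So Theorem \ref{th:main} applies to every such $f$, with $\mu_f$ transported by the conjugacy.

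The following example shows the role of the characteristic. Let $K$ have residue characteristic $p>0$, and allow $K$ itself to have characteristic $0$ or $p$. Consider
\[f(x,y)=(y,P(y)-ax),\]
where $|a-1|<1$ and $P$ is monic of degree $p$ with $\|P(y)-y^p-2y\|<1$. Both $f$ and $f^{-1}$ have integral coefficients, so $G^\pm\le\log^+\|\cdot\|$. If $|y|\ge|x|$ and $|y|>1$, then $G^+=\log|y|$, and symmetrically for $G^-$. Hence $G_f=\log^+\|\cdot\|$ and $\mu_f=\delta_{\zeta_1}$.

The reduction of $f$ is $\mathrm{id}+N$, where $N(x,y)=(y-x,y^p+y-x)$ is additive and vanishes only at the origin. For $n=p^j$, we have $(\mathrm{id}+N)^n=\mathrm{id}+N^n$. So all the fixed points of $f^n$ lie in the single residue class $\{\|z\|<1\}$.

If $K$ has characteristic $0$, Theorem \ref{th:main} shows that these points nevertheless equidistribute to $\delta_{\zeta_1}$. In particular, for each $\rho<1$, only $o(p^n)$ of them lie in $\{\|z\|\le\rho\}$, whatever the arithmetic nature of $a$ and $P$.

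If $K$ has characteristic $p$, we may take $f=\mathrm{id}+N$ itself. This is a planar version of the example $z+z^p$ (see \cite[\S5]{Okuyama}). The origin is then the only fixed point of $f^{p^j}$ for every $j$, so \eqref{eq:main} fails.

\end{document}
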